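\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tp}{tp}
\newcommand{\GG}{{\mathscr G}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\MM}{{\mathscr M}}
\newcommand{\JJ}{{\mathscr J}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}

\title{Free and stable homogeneous structures have finitely many reducts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the closed transformation monoids above the automorphism group of a homogeneous structure in a finite relational signature. Suppose that the structure has free amalgamation, possibly up to finitely many linear orders, or that it is stable. We show that every such monoid either contains one of finitely many operations whose image omits a type, or is the closure of one of finitely many permutation groups. For the random graph this is a theorem of Bodirsky and Pinsker.

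In particular, Thomas' conjecture on the finiteness of the number of reducts holds for all these structures, also after naming finitely many constants. The stable case answers two questions of Bodirsky and Bodor. The proof bounds, independently of the reduct, the number of constants needed to witness by a canonical function that a mapping does not preserve the reduct.
\end{abstract}
\maketitle

\section{Introduction}

A countably infinite relational structure is \emph{homogeneous} iff all isomorphisms between its finite substructures extend to automorphisms, and \emph{finitely homogeneous} iff moreover its signature is finite. A \emph{reduct} of a structure is a structure on the same domain which is first-order definable in it. Up to first-order interdefinability, the reducts of a finitely homogeneous structure correspond to the closed permutation groups that contain its automorphism group. Thomas~\cite{Tho91} found that the random graph has five reducts, and conjectured that every finitely homogeneous structure has only finitely many.

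Bodirsky and Pinsker~\cite{BP09} passed from groups to monoids. Their main theorem says that a closed monoid containing the automorphisms of the random graph contains a constant operation, or an injection onto a clique, or an injection onto an independent set, or else is the closure of one of the five groups. They note in~\cite{BP14} that this can also be extracted from~\cite{Tho96}. In the present paper we prove a theorem of this form for all finitely homogeneous structures with free amalgamation, for their ordered versions, and for all stable finitely homogeneous structures.

That a monoid either contains a degenerate operation or comes from a group is a general phenomenon, known from the theory of model-complete cores~\cite{Bod07,MP21}; see~\cite{MNP} for hypergraphs. The new part of our theorem is that there are only finitely many groups, which is Thomas' conjecture for these structures. The conjecture has mostly been verified by listing all reducts. This was done, among others, for $(\Q;<)$~\cite{Cam76}, the Henson graphs~\cite{Tho91}, the random hypergraphs~\cite{Tho96}, the Henson digraphs~\cite{AK18}, the random ordered graph~\cite{BPP15}, the random permutation~\cite{LP15}, the random partial order~\cite{PPPPS}, and for $(\Q;<)$ and the Henson graphs with a constant~\cite{JZ08,Pon17}. The finiteness statement in each of these results, except that for the partial order, is a special case of ours. Results for whole classes defined by abstract conditions are known for structures of slow orbit growth~\cite{BB18,Bodor20,Bodor25} and for primitive NIP structures of rank one~\cite{Sim22}. To our knowledge, the conjecture was open for free amalgamation classes. Bodirsky and Bodor~\cite{BB18} asked whether it holds for $\omega$-stable finitely homogeneous structures, and whether it holds for structures interpretable in a pure set. We answer both questions positively.

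As in~\cite{BP09}, we use Ramsey theory to make a mapping canonical after naming some constants. In the general form of this method~\cite{BPT13}, the number of constants is the arity of a relation violated by the mapping, and so depends on the reduct. We show that a bounded number of constants always suffices. The main idea is to count. A mapping which does harm only where many points are present at once can be applied repeatedly to a grid of duplicates of these points. This produces more types than a signature of bounded arity allows.

We do not obtain lists of reducts, and Thomas' conjecture remains open for arbitrary finitely homogeneous structures.

\section{Results}\label{sect:results}

For a countable set $D$, we equip $D^D$ with the topology of pointwise convergence. A monoid of operations on $D$ is \emph{closed} iff it is closed in $D^D$. A permutation group $\HH$ on $D$ is \emph{closed} iff it contains all permutations in its closure $\overline{\HH}\subseteq D^D$.

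\begin{definition}\label{def:free}
Let $\Delta$ be finitely homogeneous, and let $r\geq 0$ of its relations, denoted by $<_1,\dots,<_r$, be linear orders. We call the remaining relations \emph{proper}. Then $\Delta$ is \emph{free up to orders} iff it embeds every finite structure $A=B\cup B'$ of its signature such that
\begin{itemize}
\item $<_1,\dots,<_r$ are linear orders on $A$,
\item the substructures $B$ and $B'$ embed into $\Delta$, and
\item no tuple of a proper relation meets both $B\setminus B'$ and $B'\setminus B$.
\end{itemize}
\end{definition}

For $r=0$ this is free amalgamation. For $r=1$ it describes the Fra\"{\i}ss\'e limits of the classes in the Ne\v{s}et\v{r}il--R\"odl theorem. There is no restriction on the arities, and there may be infinitely many minimal forbidden substructures. Our results concern countably infinite structures $\Gamma$ with one of the following properties.
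\begin{itemize}
\item[(F)] $\Gamma$ has a first-order definition, with finitely many parameters, in a structure which is free up to orders.
\item[(S)] $\Gamma$ is $\omega$-stable and has a first-order interpretation, with finitely many parameters, in $(\Q;<)$.
\end{itemize}
For example, the random tournament satisfies (F), being a reduct of the random ordered graph. Every structure interpretable in a pure set satisfies (S). By a theorem of Lachlan~\cite{Lac87}, so does every stable finitely homogeneous structure.

Call an operation $e$ on the domain of $\Gamma$ \emph{collapsing} iff there is an orbit of $\Aut(\Gamma)$ on finite tuples which contains no tuple from the image of $e$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $\Gamma$ satisfy {\rm(F)} or {\rm(S)}. There are collapsing operations $e_1,\dots,e_p$ and closed permutation groups $\HH_1,\dots,\HH_q$ such that every closed monoid $\MM$ containing $\Aut(\Gamma)$ satisfies one of the following.
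\begin{enumerate}
\item $\MM$ contains one of $e_1,\dots,e_p$.
\item $\MM$ is the closure of one of $\HH_1,\dots,\HH_q$.
\end{enumerate}
\end{theorem}

For the random graph, the proof yields operations $e_i$ which treat all edges alike and all non-edges alike. A collapsing operation of this kind is constant, or is an injection onto a clique or an independent set. These are the three operations of~\cite{BP09}.

The groups in Theorem~\ref{thm:main} are simply all the closed supergroups of $\Aut(\Gamma)$.

\begin{theorem}\label{thm:groups}
If $\Gamma$ satisfies {\rm(F)} or {\rm(S)}, then only finitely many closed permutation groups contain $\Aut(\Gamma)$.
\end{theorem}

We derive this from the existence of one finite set of operations which separates all monoids from all groups.

\begin{theorem}\label{thm:separation}
Let $\Gamma$ satisfy {\rm(F)} or {\rm(S)}. There are operations $g_1,\dots,g_m$ with the following property. If a closed monoid $\MM$ and a closed group $\HH$ both contain $\Aut(\Gamma)$, and $\MM\not\subseteq\overline{\HH}$, then some $g_j$ lies in $\MM\setminus\overline{\HH}$.
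\end{theorem}

\section{Model-theoretic corollaries}

Structures with (F) or (S) are $\omega$-categorical. By the theorem of Ryll-Nardzewski, Theorem~\ref{thm:groups} therefore translates into a statement about reducts.

\begin{corollary}
If $\Gamma$ satisfies {\rm(F)} or {\rm(S)}, then it has finitely many reducts up to first-order interdefinability, and each of them is interdefinable with a structure of finite signature. In particular, Thomas' conjecture holds for all finitely homogeneous structures which have free amalgamation or are stable.
\end{corollary}
\begin{proof}
Only the claim about signatures needs an argument. For a closed group $\HH\supseteq\Aut(\Gamma)$, let $\HH^{(n)}$ be the group of permutations preserving each of the finitely many orbits of $\HH$ on $n$-tuples. These groups are closed and decrease to $\HH$. By Theorem~\ref{thm:groups}, one of them equals $\HH$.
\end{proof}

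An $\omega$-categorical structure is model-complete iff its automorphisms are dense in its self-embeddings~\cite{BP09}. Applying Theorem~\ref{thm:main} to monoids of self-embeddings gives the following.

\begin{corollary}
If $\Gamma$ satisfies {\rm(F)} or {\rm(S)}, then every reduct of $\Gamma$ is model-complete or has one of $e_1,\dots,e_p$ as a self-embedding.
\end{corollary}

For the random graph all reducts are model-complete, and they have only five monoids of self-embeddings~\cite{BP09}. Both statements fail in our generality.

\begin{example}
Expand the random graph by a generic unary predicate $P$. For a non-empty proper subset $Z$ of $\{3,4,\dots\}$, let $\Gamma_Z$ be the reduct which has, for each $n\in Z$, the relation of all $n$-tuples enumerating an induced cycle inside $P$. Let $f_n$ be an injection into $P$ which embeds the graph on $P$, and sends the other vertices onto an $n$-cycle together with isolated vertices, with no edges to $f_n[P]$. Then $f_n$ is a self-embedding of $\Gamma_Z$ iff $n\notin Z$. Hence there are continuum many monoids of self-embeddings. Since $P$ is definable in $\Gamma_Z$, no $\Gamma_Z$ is model-complete.
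\end{example}

Evans observed that Thomas' conjecture implies that permutation modules over finite fields have finite length; see~\cite[Section~1]{YBK26}. Yang, Boja\'nczyk and Klin~\cite{YBK26} proved finite length, over every field, for generically ordered free amalgamation classes of arity at most two. For finite fields we can remove the restriction on the arity.

\begin{corollary}
Let $\Delta$ be free up to orders, with domain $V$, and let $\F$ be a finite field. Then the $\Aut(\Delta)$-module $\F[V^n]$ has finite length for all $n$.
\end{corollary}
\begin{proof}
It suffices to show that $\F[X]$ has finitely many submodules, where $X$ is the set of injective tuples of some fixed length. Expand $\Delta$ by a generic function $\varphi\colon X\to\F$, coded by one relation for each non-zero value. The expansion $\Delta^+$ is free up to orders. Extend $\varphi$ linearly. For a submodule $W$, let $\HH_W$ consist of all $h\in\Aut(\Delta)$ with $\varphi(hv)=\varphi(v)$ for all $v\in W$. This is a closed group containing $\Aut(\Delta^+)$. By Theorem~\ref{thm:groups}, it is enough to recover $W$ from $\HH_W$.

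Consider the finite partial isomorphisms $h$ of $\Delta$ which satisfy $\varphi(hv)=\varphi(v)$ for all $v\in W$ supported in their domain. This family is closed under inverses. For such an $h$, the functional $\varphi h-\varphi$ extends to a functional $\psi$ on $\F[X]$ which vanishes on $W$. For any finite $A$ containing the domain of $h$, we can extend $h$ to an embedding of $(A,\varphi+\psi)$ into $\Delta^+$, and this embedding is again in the family. By back and forth, every member of the family extends to an element of $\HH_W$.

If $w\notin W$, choose a functional $\psi$ vanishing on $W$ but not on $w$, and embed $(A,\varphi+\psi)$ into $\Delta^+$ for a finite $A$ supporting $w$. We obtain $h\in\HH_W$ with $\varphi(hw)\neq\varphi(w)$. Thus $W$ is the set of all $v$ such that $\varphi(hv)=\varphi(v)$ for all $h\in\HH_W$.
\end{proof}

\section{Additional notions and notation}\label{sect:notation}

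From now on, $\Gamma$ is a structure with domain $D$ satisfying (F) or (S). To treat both cases together, we choose a structure $\Delta$ with domain $V$ which is free up to $r\geq1$ orders, and a finite set $C\subseteq V$ of parameters. In case (F), $\Delta$ is the given structure and $V=D$; if it has no order, then we expand it by a generic one. In case (S), $\Delta=(\Q;<)$. We write $\GG$ for the pointwise stabilizer of $C$ in $\Aut(\Delta)$, and $\GG_S$ for the pointwise stabilizer of $S\subseteq V$ in $\GG$.

The group $\GG$ acts on $D$ by automorphisms of $\Gamma$, with finitely many orbits and open stabilizers. Every open subgroup of $\Aut(\Q;<)$ is the pointwise stabilizer of a finite set~\cite{Tru89}. In both cases we may therefore view $D$ as a disjoint union of finitely many copies of $\GG$-orbits of tuples over $V$. We call the entries of these tuples \emph{coordinates}, and let $d\geq1$ bound their number; in case (F), $d=1$. For $X\subseteq V$, let $D(X)$ be the set of elements of $D$ whose coordinates all lie in $X$. Then $|D(X)|=O(|X|^d)$.

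Let $k\geq2$ bound the arities of $\Delta$. By homogeneity, the $\GG$-orbit of a tuple over $D$ is determined by the orbits of its subtuples of length $k$. So $\GG$ has $2^{O(n^k)}$ orbits on $D^n$.

All embeddings between subsets of $V$ are understood to be defined on $C$ and to fix it, and ``fix'' always means pointwise. An embedding of $X$ acts on $D(X)$ coordinatewise, and agrees on each finite set with an element of $\GG$. We say that $g\colon D\to D$ is \emph{derived} from $f\colon D\to D$ iff it lies in the closure of $\{\beta f\alpha:\alpha,\beta\in\GG\}$. This relation is transitive, and a closed monoid containing $\Aut(\Gamma)$ and $f$ contains all operations derived from $f$.

We will use the following standard consequences of homogeneity. A countable structure all of whose finite substructures embed into $\Delta$ embeds into $\Delta$, and the embedding can be prescribed on a finite substructure. Hence Definition~\ref{def:free} also applies to countable $A$. A \emph{copy of $\Delta$} is a subset of $V$ which induces a structure isomorphic to $\Delta$. Since $\Delta$ has strong amalgamation, cofinite subsets of copies are copies. A copy containing a finite set $U\supseteq C$ is the image of a self-embedding of $\Delta$ which fixes $U$.

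\begin{definition}
Let $C\subseteq U\subseteq V$ be finite. A \emph{strip system over $U$} consists, for each $l\leq r$, of a partition of $V\setminus U$ into finitely many non-empty $<_l$-convex subsets of $V$, the \emph{$l$-strips}. The $l$-strips and the points of $U$ are together linearly ordered by $<_l$. Two $l$-strips are \emph{neighbors} iff they are consecutive in this order.
\end{definition}

\begin{lemma}[The moving lemma]\label{lem:moving}
Let a strip system over $U$ be given whose strips are infinite, and let $U\subseteq A\subseteq V$. For each $l$, assign to every $x\in A\setminus U$ an $l$-strip $J_l(x)$, in such a way that $J_l$, extended by the identity on $U$, is weakly increasing for $<_l$. Then some embedding of $A$ fixes $U$ and sends every $x\in A\setminus U$ into $J_1(x)\cap\dots\cap J_r(x)$.
\end{lemma}
\begin{proof}
Pick two points in each strip, and let $P$ be the set of all these points. Take the union of $U\cup P$ with an isomorphic image of $A$ which meets it exactly in $U$, adding no tuples to proper relations. For each $l$-strip $J$, insert the points $x$ with $J_l(x)=J$, in their order from $A$, between the two points picked in $J$. By monotonicity, this extends $<_l$ to a linear order on the union. Now embed the union into $\Delta$, fixing $U\cup P$. The claim follows since strips are convex.
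\end{proof}

\section{Ramsey-theoretic preliminaries}

A class of finite ordered structures is a \emph{Ramsey class} iff for all members $A,B$ there is a member $B^+$ such that, whenever the copies of $A$ in $B^+$ are $2$-colored, some copy of $B$ in $B^+$ has all its copies of $A$ in one color. A structure is \emph{irreducible} iff any two distinct elements occur together in a tuple of a relation other than the distinguished orders. We need two known results.

\begin{theorem}[of~\cite{NR77,NR83}]\label{thm:NR}
In a finite relational signature, the class of all finite linearly ordered structures which embed no member of a given set of irreducible ordered structures is a Ramsey class.
\end{theorem}

\begin{theorem}[of~\cite{Bod14}]\label{thm:superposition}
Let two Ramsey classes of ordered structures with strong amalgamation have disjoint finite relational signatures. Then the structures in the joint signature whose two reducts lie in the respective classes form a Ramsey class.
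\end{theorem}

\begin{lemma}\label{lem:ramsey}
The finite structures which embed into $\Delta$ form a Ramsey class.
\end{lemma}
\begin{proof}
Add new binary symbols $O_1,\dots,O_r$, regarded as proper. For a finite $A$ embedding into $\Delta$, let $A^*$ be the expansion in which $O_l$ equals $<_l$. Consider the class of finite structures in which all $<_l$ are linear orders, and in which every irreducible substructure is isomorphic to some $A^*$ once $<_2,\dots,<_r$ are forgotten. It arises from a class as in Theorem~\ref{thm:NR} by adding $r-1$ arbitrary linear orders. So it is a Ramsey class by Theorem~\ref{thm:superposition}.

Given $A$ and $B$, take a witness for $A^*$ and $B^*$ in this class. Delete from its proper relations every tuple containing two elements on which some $O_l$ disagrees with $<_l$, and then forget the $O_l$. Call the result $B^+$. On an irreducible substructure of $B^+$ each $O_l$ agreed with $<_l$, so nothing was deleted there, and the substructure embeds into $\Delta$. By Definition~\ref{def:free} and induction on the size, all substructures of $B^+$ embed into $\Delta$. Copies of $A^*$ and $B^*$ have become copies of $A$ and $B$, and all copies of $A$ inside a copy of $B^*$ arise in this way. Hence $B^+$ is a witness for $A$ and $B$.
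\end{proof}

\begin{definition}
Let $C\subseteq U\subseteq V$ be finite. An operation $f\colon D\to D$ is \emph{canonical over $U$} iff for every finite $X\supseteq U$ and every embedding $\iota$ of $X$ fixing $U$, there is $\beta\in\GG$ such that $f\iota=\beta f$ on $D(X)$. For a strip system $\JJ$ over $U$, we say that $f$ is \emph{canonical over $(U,\JJ)$} iff this holds for those $\iota$ which in addition keep every point of $X\setminus U$ in its strips.
\end{definition}

By Lemma~\ref{lem:ramsey} and~\cite{KPT05}, the group $\Aut(\Delta)$ is extremely amenable, and so are its open subgroups $\GG_S$~\cite{BPT13}. The canonization theorem of~\cite{BPT13,BP16}, applied to the actions of $\GG_S$ and $\GG$ on $D$, therefore gives the following.

\begin{theorem}[of~\cite{BPT13,BP16}]\label{thm:canon}
For every $f\colon D\to D$ and every finite $S\supseteq C$, the closure of $\{\beta f\alpha:\beta\in\GG,\ \alpha\in\GG_S\}$ contains an operation which is canonical over $S$.
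\end{theorem}

Call two operations \emph{equivalent} iff each is derived from the other.

\begin{lemma}\label{lem:finite}
For each $c$, the operations which are canonical over some set of at most $c$ points fall into finitely many equivalence classes.
\end{lemma}
\begin{proof}
Up to $\GG$ there are finitely many such sets, so we may fix one, say $S$. An operation which is canonical over $S$ induces a map from the $\GG_S$-orbits on $D^k$ to the $\GG$-orbits on $D^k$. There are finitely many such maps. If $g$ and $g'$ induce the same one, then $g(a)$ and $g'(a)$ lie in the same $\GG$-orbit for every finite tuple $a$, so $g$ and $g'$ are equivalent.
\end{proof}

\section{Locating the failure of a mapping}

In this section, $\HH$ is a closed group containing $\Aut(\Gamma)$. None of the bounds we obtain will depend on it.

\begin{definition}
Let $f\colon D\to D$. A finite set $X$ with $C\subseteq X\subseteq V$ is \emph{good} for $f$ iff $f$ agrees on $D(X)$ with an element of $\HH$, and \emph{bad} otherwise.
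\end{definition}

Finite supersets of bad sets are bad, and $f\in\overline{\HH}$ iff $f$ has no bad set. Composing $f$ on the left with an element of $\HH$ does not change the bad sets. For a self-embedding $\iota$ of $\Delta$, a set $X$ is bad for $f\iota$ iff $\iota[X]$ is bad for $f$. If $f$ is canonical over $(U,\JJ)$, then an embedding which fixes $U$ and keeps all points in their strips sends bad sets containing $U$ to bad sets.

We show that only boundedly many points, and only boundedly many strips, can be met by all bad sets. For this we duplicate parts of a bad set.

Let $T\supseteq C$ be finite and $l\leq r$. Let $T=T_0\cup T_1\cup\dots\cup T_n$ be a partition such that $C\subseteq T_0$, and such that $T_1,\dots,T_n$ are non-empty and $<_l$-convex in $T$. The associated \emph{grid} consists of $T_0$ and of pairwise disjoint \emph{duplicates} $T_i^j=\{t^j:t\in T_i\}$, for $1\leq i\leq n$ and $j\geq1$. A \emph{transversal} is a set
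\[
T_\sigma=T_0\cup T_1^{\sigma_1}\cup\dots\cup T_n^{\sigma_n},\qquad \sigma=(\sigma_1,\dots,\sigma_n).
\]
In the order $<_l$, we replace each $T_i$ with $i\geq1$ by $T_i^1<_lT_i^2<_l\cdots$, each duplicate being ordered like $T_i$. In every other order, we replace each $t\notin T_0$ by the increasing sequence $t^1,t^2,\dots$. A tuple belongs to a proper relation iff it lies within a transversal and its projection to $T$ belongs to that relation.

The projection of each transversal onto $T$ is an isomorphism. A finite subset of the grid which meets two duplicates of the same $T_i$ is the union of two smaller sets as in Definition~\ref{def:free}. By induction, it embeds into $\Delta$. So we may regard the grid as a subset of $V$ containing $T_0$. We write $[N]$ for $\{1,\dots,N\}$.

\begin{lemma}[The counting lemma]\label{lem:counting}
If $n>dk$ and $N$ is large enough, then some subset of $[N]^n$ is not of the form
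\[
P(z)=\{\sigma\in[N]^n: T_\sigma\text{ is bad for }z\}
\]
for any $z\colon D\to D$.
\end{lemma}
\begin{proof}
The union $A$ of these transversals has at most $N|T|$ points, so $|D(A)|=O(N^d)$. The set $P(z)$ depends only on the $\GG$-orbit of the tuple $(z(a))_{a\in D(A)}$. There are $2^{O(N^{dk})}$ such orbits, but $2^{N^n}$ subsets of $[N]^n$.
\end{proof}

This comparison is the one behind the notion of $n$-dependence; see~\cite{CPT19}. Duplication of points is also used, in a linear setting, in~\cite{YBK26}. We begin with points in case (F).

\begin{lemma}\label{lem:pointsF}
Assume {\rm(F)}, and let $f$ have a bad set. Then at most $k$ points outside $C$ belong to all bad sets of $f$.
\end{lemma}
\begin{proof}
Suppose that $n=k+1$ distinct points $u_1,\dots,u_n\notin C$ belong to all bad sets. As $n\geq3$, every set $C\cup\{x,y\}$ is good, so $f$ is injective. Take a bad set $T$, and form the grid with $T_i=\{u_i\}$. For arbitrary $N$, we show that every subset of $[N]^n$ equals $P(z)$ for an injective $z$. This contradicts Lemma~\ref{lem:counting}.

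The identity gives the empty set. Now let $z$ be injective and $\sigma\in[N]^n\setminus P(z)$. Since $T_\sigma$ is good for $z$, there is $h\in\HH$ such that $hz$ restricts to the projection of $T_\sigma$ onto $T$. Put $z'=fhz$. Then $T_\sigma$ is bad for $z'$, because $T$ is bad for $f$.

Let $\sigma'\neq\sigma$, say $\sigma'_i\neq\sigma_i$. As $hz$ is injective and sends $u_i^{\sigma_i}$ to $u_i$, the set $hz[T_{\sigma'}]$ does not contain $u_i$. It is therefore good for $f$, and on $T_{\sigma'}$ we have $z'=h'z$ for some $h'\in\HH$. So $\sigma'\in P(z')$ iff $\sigma'\in P(z)$. Hence $P(z')=P(z)\cup\{\sigma\}$, and the claim follows by induction.
\end{proof}

In case (S) this argument does not apply, since a point of $V$ can be a coordinate of infinitely many elements of $D$. We use forking instead. Let $\Gamma'$ be a reduct of $\Gamma$ with $\Aut(\Gamma')=\HH$. It is $\omega$-categorical and $\omega$-stable. By~\cite{CHL85}, it has finite rank, and each of its strictly minimal sets is disintegrated or is an affine or projective geometry over a finite field. The latter is impossible, because no infinite group is interpretable in a finitely homogeneous structure such as $(\Q;<)$~\cite{Mac91}. By~\cite{Goo91}, an $\omega$-stable theory of finite rank whose minimal types are all trivial is \emph{totally trivial}: if a tuple $a$ is independent over a set $B$ from each entry of a tuple $b$, then it is independent from $b$ over $B$. The next proof adapts Shelah's argument for independent systems of models~\cite[Chapter~XII]{She90}.

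\begin{lemma}\label{lem:pointsS}
Assume {\rm(S)}, and let $f$ have a bad set. Then at most $2d$ points outside $C$ belong to all bad sets of $f$.
\end{lemma}
\begin{proof}
Suppose that all bad sets contain a set $U\subseteq V\setminus C$ with $|U|=2d+1$. Types, independence and elementary maps refer to a sufficiently saturated elementary extension of $\Gamma'$. For $P\subseteq U$, let $M_P=D((V\setminus U)\cup P)$. If $P\neq U$, then $f$ is elementary on $M_P$. The sets $M_P$ with $|P|\leq d$ cover $D$. List these $P$ by non-decreasing size. We show by induction that $f$ is elementary on the union of each initial segment of the $M_P$. Then $f$ is elementary on $D$, so $f\in\overline{\HH}$ by $\omega$-categoricity, a contradiction.

Let $P\neq\emptyset$ be the next set, and let $E$ be the union of the earlier sets $M_{P'}$. Put $B=\bigcup_{P'\subsetneq P}M_{P'}$, so that $B\subseteq E\cap M_P$. Let $b$ be a tuple from $E$.

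For every tuple $a$ from $M_P$, there is $\alpha\in\GG$ which moves $U\setminus P$ into $V\setminus U$ and fixes all coordinates of $a$ and $b$ outside $U\setminus P$. It fixes $a$, and it sends an entry of $b$ from an earlier $M_{P'}$ into $M_{P'\cap P}\subseteq B$. Thus $\tp(b/M_P)$ is finitely satisfiable in $B$. In particular, $b$ is independent from $M_P$ over $B$. Moreover, $\tp(b/B)$ is stationary: it has a $B$-invariant global non-forking extension, and all its global non-forking extensions are conjugate over $B$.

By the induction hypothesis, we can compose $f$ with an automorphism of the elementary extension so as to obtain a map $g$ which is the identity on $E$. Let $a$ be a tuple from $M_P$, and let $b_i\in M_{P'}$ be an entry of $b$, with $P'$ earlier than $P$. Since $|P\cup P'|\leq2d$, the map $g$ is elementary on $M_{P\cup P'}$. This set contains $a$, $b_i$ and $B$, and $g$ fixes $b_i$ and $B$. Hence $g(a)$ is independent from $b_i$ over $B$. By total triviality, $g(a)$ is independent from $b$ over $B$. As $\tp(g(a)/B)=\tp(a/B)$ and $\tp(b/B)$ is stationary, $(g(a),b)$ and $(a,b)$ have the same type. So $g$, and hence $f$, is elementary on $E\cup M_P$.
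\end{proof}

We turn to strips, where one argument covers both cases.

\begin{lemma}\label{lem:strips}
Let $f$ have a bad set and be canonical over $(U,\JJ)$, where all strips of $\JJ$ are infinite. Let $n=dk+1$, and let $J_0<_lJ_1<_l\dots<_lJ_{2n}$ be $l$-strips, each a neighbor of the next. Then some bad set of $f$ is disjoint from one of $J_1,J_3,\dots,J_{2n-1}$.
\end{lemma}
\begin{proof}
Suppose not. Take a bad set $T\supseteq U$, and form the grid with $T_i=T\cap J_{2i-1}$ for $1\leq i\leq n$. By Lemma~\ref{lem:moving}, we may place the grid in $V$ over $U$ so that each of its points lies in the same strips as its projection to $T$. We keep the notation $T_0$ and $T_i^j$ for the parts of the grid in this position. By canonicity, all transversals are bad for $f$.

Fix $N$. A \emph{layout of length $L$} consists of a map $z\colon D\to D$ and of \emph{blocks} $B_{i,j}$, for $i\in[n]$ and $j\in[N]$. Here $B_{i,j}$ is a union of $L$ duplicates of $T_i$, and $B_{i,1}<_l\dots<_lB_{i,N}$. For $\sigma\in[N]^n$, let
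\[
A_\sigma=T_0\cup B_{1,\sigma_1}\cup\dots\cup B_{n,\sigma_n}.
\]
The layout \emph{realizes} $P\subseteq[N]^n$ iff $A_\sigma$ is good for $z$ whenever $\sigma\notin P$, and all transversals contained in $A_\sigma$ are bad for $z$ whenever $\sigma\in P$. This property survives if we shrink the blocks.

We claim that every $P$ is realized by layouts of all lengths. In a layout of length $1$, an element of $\GG$ sends $T_i^j$ to $B_{i,j}$ for all $i,j$ and fixes $T_0$. So the claim implies that every $P$ is of the form $P(z)$, contradicting Lemma~\ref{lem:counting} for large $N$.

The empty set is realized by the identity. Assume the claim for $P$, let $\sigma\notin P$, and let $L\geq1$. Choose $R$ such that $d\,|D(X)|\leq R$ whenever $|X|\leq NL|T|$, and choose $M>nR$. Take a layout of length $LM$ realizing $P$. After composing with an element of $\HH$, we may assume that $z$ is the identity on $D(A_\sigma)$.

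We first shrink the blocks to length $L$. The blocks other than the $B_{i,\sigma_i}$ are shrunk arbitrarily. Each $B_{i,\sigma_i}$ is cut into $M$ pieces of $L$ consecutive duplicates, and replaced by one of these pieces, chosen uniformly and independently at random. Let $I_i\subseteq J_{2i-1}$ be the $<_l$-convex hull in $V$ of the chosen piece. Let $X_i$ be the union of $T_0$ and all shrunk blocks except $B_{i,\sigma_i}$, and let $Y_i$ be the set of all coordinates of elements of $z[D(X_i)]$. Then $|Y_i|\leq R$, and $Y_i$ does not depend on the $i$-th choice. The hulls of the $M$ pieces are pairwise disjoint, so $I_i$ meets $Y_i$ with probability at most $R/M<1/n$. We can therefore fix the choices so that $I_i\cap Y_i=\emptyset$ for all $i$.

By Lemma~\ref{lem:moving}, there is a self-embedding $\alpha$ of $\Delta$ fixing $U$ which, for each $i$, moves the points of $J_{2i-1}$ below $I_i$ into $J_{2i-2}$ and those above $I_i$ into $J_{2i}$, and which otherwise keeps all points in their strips. Put $z'=f\alpha z$.

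On $D(A_\sigma)$ we have $z'=f\alpha$, and $\alpha$ keeps the points of $A_\sigma$ in their strips. Hence all transversals in $A_\sigma$ are bad for $z'$. Now let $\sigma'\neq\sigma$, say $\sigma'_i\neq\sigma_i$. Then $A_{\sigma'}\subseteq X_i$, so $\alpha z$ maps $D(A_{\sigma'})$ into $D(\alpha[Y_i]\cup C)$. The set $\alpha[Y_i]\cup C$ is disjoint from $J_{2i-1}$, and hence good for $f$. So on $D(A_{\sigma'})$ we have $z'=h'z$ for some $h'\in\HH$. It follows that $z'$ and the shrunk blocks realize $P\cup\{\sigma\}$.
\end{proof}

\section{Proof of the main theorem}

We can now bound the number of constants. Put
\[
u=|C|+\max(k,2d)\qquad\text{and}\qquad c=u+r(u+1)(2dk+1).
\]

\begin{proposition}\label{prop:bounded}
Let $\HH$ be a closed group containing $\Aut(\Gamma)$, and let $f\in D^D\setminus\overline{\HH}$. Then some operation outside $\overline{\HH}$ is derived from $f$ and is canonical over a set of at most $c$ points.
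\end{proposition}
\begin{proof}
For $U\subseteq V$, call $g$ \emph{$U$-admissible} iff it is derived from $f$, has a bad set, and all its bad sets contain $U$. The operation $f$ itself is $C$-admissible. By Lemmas~\ref{lem:pointsF} and~\ref{lem:pointsS}, a $U$-admissible operation can exist only if $|U|\leq u$. Fix a set $U\supseteq C$ of maximal size for which one exists, and say \emph{admissible} for $U$-admissible. If $g$ is admissible, and $\iota$ is a self-embedding of $\Delta$ which fixes $U$ and whose image contains a bad set of $g$, then $g\iota$ is admissible.

\smallskip
\emph{Step 1: Finite sets can be avoided.} Let $g$ be admissible, let $W$ be a copy of $\Delta$ containing a bad set of $g$, and let $F\subseteq W\setminus U$ be finite. We claim that $W\setminus F$ contains a bad set of $g$.

Choose $F'\subseteq F$ minimal such that $W'=(W\setminus F)\cup F'$ contains a bad set. Then every bad subset of $W'$ contains $F'$. As $W'$ is a copy of $\Delta$, it is the image of a self-embedding $\iota$ fixing $U$. All bad sets of $g\iota$ contain $U\cup\iota^{-1}[F']$. By the maximality of $U$, we get $F'=\emptyset$.

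\smallskip
\emph{Step 2: Some admissible operation is canonical over $U$ and a strip system.} Take an admissible operation and a bad set $S$ for it, and apply Theorem~\ref{thm:canon}. The resulting operation $g$ is canonical over $S$. It is again admissible, and $S$ is bad for it, because the elements of $\GG_S$ fix $S\supseteq U$.

By Step~1, $g$ has a bad set $T$ with $T\cap S=U$. Amalgamate $S\cup T$ and an isomorphic image of $\Delta$ over $T$, extending the orders in any way and adding no tuples to proper relations. Embed the result into $\Delta$, fixing $S\cup T$. This gives a copy $W_0\supseteq T$ of $\Delta$ with $W_0\cap S=U$, such that no tuple of a proper relation meets both $W_0\setminus T$ and $S\setminus U$. By Step~1 again, the copy $W=W_0\setminus(T\setminus U)$ contains a bad set.

No tuple of a proper relation meets both $W\setminus U$ and $S\setminus U$. Therefore, consider any embedding between subsets of $W$ which fixes $U$ and preserves the position of each point relative to $S$ in all orders. It remains an embedding when we extend it by the identity on $S$. Let $\iota$ be a self-embedding with image $W$ which fixes $U$. For each $l$, take as $l$-strips the non-empty preimages under $\iota$ of the intervals into which $S$ cuts $(V\setminus S;<_l)$. Since $g$ is canonical over $S$, the admissible operation $g\iota$ is canonical over $U$ and this strip system.

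\smallskip
\emph{Step 3: Few strips suffice.} Choose an admissible $g$ and a strip system $\JJ$ over $U$ such that $g$ is canonical over $(U,\JJ)$ and the total number of strips is minimal. If a self-embedding $\iota$ fixes $U$, then $g\iota$ is canonical over $U$ and the non-empty preimages of the strips. By minimality, every copy of $\Delta$ which contains a bad set of $g$ meets every strip. By Step~1, all strips are therefore infinite.

Moreover, every bad set $T$ meets every strip $J$ which has a neighbor $J'$. Indeed, Lemma~\ref{lem:moving} gives a self-embedding which fixes $U$, moves $J$ into $J'$, and otherwise keeps all points in their strips. If $T$ were disjoint from $J$, then its image would be a bad set inside a copy of $\Delta$ disjoint from $J$.

It now follows from Lemma~\ref{lem:strips} that, for each $l$, each of the at most $u+1$ intervals into which $U$ cuts $(V\setminus U;<_l)$ consists of at most $2dk+2$ strips.

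\smallskip
\emph{Step 4: Strips can be replaced by constants.} Fix a bad set $T$ of $g$. Consider an order $<_l$ and one of the intervals just mentioned, with strips $J_0<_l\dots<_lJ_s$. For $1\leq j\leq s$, let $p_j$ be the $<_l$-least point of $T\cap J_j$, which exists by Step~3. To a point $x$ of the interval assign the strip $J_j$, where $j$ is the number of those $p_1,\dots,p_s$ which are $\leq_l x$. Do this for all orders and intervals, and let $P$ be the set of all the points $p_j$. Then $|U\cup P|\leq c$.

The assignment is weakly increasing, so Lemma~\ref{lem:moving} provides a self-embedding $\iota$ which fixes $U$ and sends each point into its assigned strips. The points of $T\setminus U$ are assigned their own strips. Hence $T$ is bad for $g\iota$, and $g\iota\notin\overline{\HH}$. The strips of $\iota(x)$ depend only on the position of $x$ relative to $U\cup P$ in the orders. Hence $g\iota$ is canonical over $U\cup P$.
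\end{proof}

By Lemma~\ref{lem:finite}, we can choose representatives $g_1,\dots,g_m$, up to equivalence, of the operations which are canonical over at most $c$ points. These do not depend on $\HH$.

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Apply Proposition~\ref{prop:bounded} to some $f\in\MM\setminus\overline{\HH}$. The resulting operation lies in $\MM\setminus\overline{\HH}$, and so does the $g_j$ equivalent to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
If $\HH'$ and $\HH$ are closed groups with $\HH'\not\subseteq\HH$, then $\overline{\HH'}\not\subseteq\overline{\HH}$. By Theorem~\ref{thm:separation}, a closed group $\HH\supseteq\Aut(\Gamma)$ is thus determined by the set $\{j:g_j\in\overline{\HH}\}$. So there are at most $2^m$ such groups.
\end{proof}

What remains is the familiar argument for the existence of cores; compare~\cite{Bod07,MP21}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
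Let $\HH_1,\dots,\HH_q$ be the closed groups containing $\Aut(\Gamma)$. Let $e_1,\dots,e_p$ represent, up to equivalence, the collapsing operations which are canonical over $C$; there are finitely many by Lemma~\ref{lem:finite}.

For $a,b\in D^n$, write $a\to b$ iff $b=f(a)$ for some $f\in\MM$. This is a quasi-order with finitely many classes, each a union of orbits of $\Aut(\Gamma)$. Call $a$ \emph{terminal} iff $a\to b$ always implies $b\to a$. Every tuple is sent to a terminal one by some element of $\MM$, and all elements of $\MM$ send terminal tuples to terminal tuples.

Suppose first that some $n$-tuple is not terminal. Given a finite subset of $D$, we can treat its $n$-tuples one after the other, and obtain an element of $\MM$ which sends all of them to terminal tuples. Since $\GG$ has finitely many orbits on tuples of each length and $\MM$ is closed, K\H{o}nig's lemma yields $f\in\MM$ which sends all $n$-tuples to terminal ones. This operation is collapsing, and so is every operation derived from it. By Theorem~\ref{thm:canon} with $S=C$, the monoid $\MM$ contains one of the $e_i$.

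Suppose now that all tuples are terminal. Then the finite restrictions of elements of $\MM$ are injective, and their family is closed under inverses. Each of them can be extended within the family to any further point. By back and forth, each extends to a permutation which, together with its inverse, lies in $\MM$. So $\MM$ is the closure of its group of invertible elements. This group is closed and contains $\Aut(\Gamma)$, and hence is one of the $\HH_j$.
\end{proof}

Only Lemmas~\ref{lem:pointsF} and~\ref{lem:pointsS} treat the cases (F) and (S) by different arguments. We do not know whether a bound as in these lemmas holds for every structure interpretable in a structure which is free up to orders. This is open to us even for unstable structures interpretable in $(\Q;<)$, where such a bound would give all three theorems by the proofs above.

\end{document}
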